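\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\E{\mathbb{E}}
\def\G{\mathcal{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\title{Variations on the distinct areas problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $n$ points in $\R^3$, not all on a line, span at least
$$n^{1-o(1)}$$
triangles of distinct areas, all with a common side. The exponent $1$ is optimal, and replaces the exponent $2/3$ of Dumitrescu, Sharir and T\'oth. The same bound is obtained for the volumes of $(d-1)$-dimensional simplices in $\R^d$, for every $d\geq 3$. Both results come from an expander estimate for the resultants of binary quadratic forms.
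\end{abstract}

\section{Introduction}

For a set $P$ of $n$ points in Euclidean space, not all on a line, let $\Delta(P)$ be the set of non-zero areas of triangles with vertices in $P$. If $P$ consists of equally spaced points, shared evenly between two parallel lines, then
\begin{equation}\label{example}
|\Delta(P)|=\left\lfloor (n-1)/2\right\rfloor .
\end{equation}
Erd\H{o}s, Purdy and Straus \cite{EPS} studied how few distinct areas, and more generally how few distinct volumes of simplices, a set can determine. In the plane the answer is known. Burton and Purdy \cite{BP} gave a linear lower bound, and Pinchasi \cite{Pin} showed that \eqref{example} is the minimum. Dumitrescu and T\'oth \cite{DT} proved a linear bound for full-dimensional simplices in every dimension.

In all of these cases, the signed volume is an affine function of each vertex. This fails for triangles in $\R^3$, where the apexes giving a fixed area over a fixed base form a cylinder. Using incidences between points and cylinders, Dumitrescu, Sharir and T\'oth \cite{DST} proved that
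\begin{equation}\label{old}
|\Delta(P)|\gg n^{2/3}/\beta(n)
\end{equation}
for $P\subset\R^3$, where $\beta$ grows extremely slowly. They left open whether the truth is linear, and we know of no later improvement to \eqref{old}. Our main result determines the exponent in this problem:
\begin{equation}\label{new}
|\Delta(P)|\gg n\exp\left(-C(\log n)^{2/3}(\log\log n)^{1/3}\right).
\end{equation}
We do not remove the subpolynomial factor between \eqref{example} and \eqref{new}.

The plan of the proof has parallels in the work of Murphy, Roche-Newton and Shkredov \cite{MRS} on the sum-product problem. They treat the expander $A(A+a)$ as a weight multiplied by an additive shift, and average the number of coincidences over the shift. This shows that at least half of the elements $a\in A$ are good shifts. In their main theorem, an excess of coincidences is used to pass to a more structured subset.

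It is not obvious that triangle areas have this shape. However, vectors in $\R^3$ are classically identified with binary quadratic forms, and under this identification $|u\times w|^2$ is a constant multiple of a resultant. Once a vertex has been placed at the origin, the squared area of a triangle is therefore
\begin{equation}\label{shape}
\omega_u\,\omega_w\,(\zeta_w-\zeta_u)(\zeta_w-\zeta_u')(\zeta'_w-\zeta_u)(\zeta'_w-\zeta'_u).
\end{equation}
Here $\zeta_u,\zeta'_u$ are complex numbers depending on the direction of $u$, and $\omega_u$ is a weight over which we have no control. So the area is a weighted product of additive shifts. We show that if most shifts $u$ produce many coincidences, then the same is true inside a much smaller subset. Repeating this step gives a contradiction.

In \cite{MRS} the average over shifts is controlled by the Szemer\'edi--Trotter Theorem. To reach the optimal exponent we use the product formula of a number field instead. The idea of specialising to a number field, reading the product formula as a statement about overlaps of balls, and deducing a variance bound, comes from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. Claim \ref{variance} below is a version of it. We do not use that theorem, and it does not directly give \eqref{new}: projecting along a side of the triangle does produce a pinned distance problem in the plane, but the pin is prescribed and could be exceptional. Much of our work goes into the arbitrary weights in \eqref{shape}, and into the fact that all four factors involve the same two pairs of roots.

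\subsection*{Structure of this paper}

Section 2 lists the results. The preliminary lemmas are proved in section 3, and \eqref{new} is deduced from them in section 4. Section 5 deals with higher dimensions. Apart from basic facts about heights, the only outside result we need is Beck's Theorem, which is quoted in section 4.

\subsection*{Notation}

We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|\leq CY$ for an absolute constant $C$. Logarithms are natural. For $n\geq3$, put
$$\Phi(n):=\exp\left(C_0(\log n)^{2/3}(\log\log n)^{1/3}\right),$$
where $C_0$ is a sufficiently large absolute constant.

Let $K$ be a number field. For a place $v$, the absolute value $|\cdot|_v$ extends the standard one on $\Q$. \emph{Every sum $\sum_v$ is taken with the weights $[K_v:\Q_v]/[K:\Q]$.} The product formula then reads $\sum_v\log|\alpha|_v=0$ for $\alpha\neq0$. Put $\iota_v=1$ if $v$ is archimedean and $\iota_v=0$ otherwise, so that $\sum_v\iota_v=1$. The Weil height $h(\alpha)=\frac12\sum_v\big|\log|\alpha|_v\big|$, with $h(0)=0$, satisfies
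\begin{equation}\label{heights}
h(\alpha\beta^{\pm1})\leq h(\alpha)+h(\beta),\qquad h(\alpha\pm\beta)\leq h(\alpha)+h(\beta)+\log2;
\end{equation}
see \cite[Chapter 1]{BG}.

For non-zero $x,y\in K^2$, let $\|x\|_v$ be the Euclidean norm if $v$ is archimedean, and the maximum norm otherwise. Define
$$h(x):=\sum_v\log\|x\|_v\geq0,\qquad \delta_v(x,y):=\frac{|\det(x,y)|_v}{\|x\|_v\|y\|_v}\leq1.$$
Both depend only on the corresponding points of $\PP^1(K)$, and $h((\alpha,1))=h(\alpha)+O(1)$. The chordal metric $\delta_v$ is an ultrametric when $v$ is finite. When $v$ is archimedean, it is the Euclidean distance on a sphere of diameter $1$ in $\R^3$. Finally, for distinct points $x,y$ we put
$$\lambda_v(x,y):=-\log\delta_v(x,y)+c_0\iota_v,$$
where $c_0\geq0$ is the absolute constant supplied by Lemma \ref{balls}. The product formula gives
\begin{equation}\label{PF}
\sum_v\lambda_v(x,y)=h(x)+h(y)+c_0.
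\end{equation}

\section{Statement of results}

\subsection{Preliminary Results - Applications of the Product Formula}

The first lemma expresses $\lambda_v$ as an overlap of balls, in the same way at every place.

\begin{lemma}\label{balls}
There are absolute constants $c_0,c_1\geq0$ with the following property. For each place $v$ and each $\tau>0$ there is a measure $\nu_{v,\tau}$ on a family of subsets of $\PP^1(K)$, called the balls of depth $\tau$, such that for all distinct $x,y\in\PP^1(K)$:
\begin{enumerate}
\item[(i)] $\nu_{v,\tau}\{B:x\in B\}=1$;
\item[(ii)] $\int_0^\infty\nu_{v,\tau}\{B:x,y\in B\}\,d\tau=\lambda_v(x,y)$;
\item[(iii)] if a ball of depth $\tau$ contains $x$ and $y$, then $\lambda_v(x,y)\geq\tau-c_1\iota_v$.
\end{enumerate}
\end{lemma}

For the remaining lemmas, fix a sufficiently large integer $N$ and put $L:=\log N$. A \emph{system} of degree $m\in\{1,2\}$ is a set $Q$ of at most $N$ binary forms
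$$p(X)=\prod_{j=1}^m\det(X,\zeta_{p,j}),\qquad \zeta_{p,j}\in K^2\setminus\{0\},$$
no two of which have a common root in $\PP^1(K)$. For distinct $a,p\in Q$ we have
$$\Res(a,p)=\prod_{i,j}\det(\zeta_{a,i},\zeta_{p,j})\neq0.$$
The \emph{class} of $p$ with respect to $a$ is
$$[p]_a:=\{q\in Q\setminus\{a\}:\ |\Res(a,q)|_v=|\Res(a,p)|_v\text{ for every }v\}.$$
Classes are unaffected by an invertible linear change of variables. We call $Q$ \emph{$(k,\gamma)$-degenerate} if all but at most $\gamma|Q|^2$ pairs $(a,p)\in Q^2$ satisfy $a\neq p$ and $|[p]_a|\geq k$. A non-empty system with this property has at least $k$ elements if $\gamma<1$.

\begin{lemma}\label{subsets}
Let $Q$ be $(k,\gamma)$-degenerate and let $Q'\subset Q$. Then all but at most $2\gamma|Q|^2$ pairs $(a,p)\in Q\times Q'$ satisfy $a\neq p$ and $|[p]_a\cap Q'|\geq\gamma k$. In particular, if $|Q'|\geq\theta|Q|$, then $Q'$ is $(\gamma k,2\gamma/\theta^2)$-degenerate.
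\end{lemma}

Write $\lambda_v(\xi,p):=\sum_j\lambda_v(\xi,\zeta_{p,j})$ for a point $\xi$ and a form $p$. Define
$$\Sigma(Q):=\sum_v\E\,|\lambda_v(\xi,p)-\lambda_v(\xi,q)|,$$
where $a,p,q$ are distinct random elements of $Q$ and $\xi$ is a random root of $a$. We call $Q$ \emph{balanced} if there is some $T\geq1$ such that all roots have height at most $T$ and $\Sigma(Q)\geq T/L^2$.

\begin{lemma}\label{balanced}
Let $Q$ be $(k,\gamma)$-degenerate, with $\gamma\leq L^{-300}$ and $k\geq\gamma^{-5}$. If $m=2$, suppose also that no two-dimensional space of forms contains more than $|Q|/8$ elements of $Q$. Then, after an invertible linear change of variables, $Q$ has a balanced subset of size at least $|Q|/4$.
\end{lemma}

The next lemma is the heart of the argument. No attempt has been made to optimise the powers of $L$.

\begin{lemma}\label{mainlemma}
Let $Q$ be balanced and $(k,\gamma)$-degenerate, with $\gamma\leq L^{-290}$ and $k\geq\gamma^{-4}$. Then $Q$ has a non-empty $(\gamma k/8,L^{281}\gamma)$-degenerate subset of size at most $3k^{-1/4}|Q|$.
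\end{lemma}

\subsection{Main Results}

Iterating these lemmas gives an expander estimate for resultants.

\begin{theorem}\label{resultants}
Let $Q$ be a set of $N\geq3$ pairwise coprime binary quadratic forms over $\C$. Then, for at least half of the elements $a\in Q$,
$$|\{\Res(a,p):p\in Q\setminus\{a\}\}|\gg N/\Phi(N).$$
\end{theorem}

Its geometric consequence is the following sharper form of \eqref{new}.

\begin{theorem}\label{areas}
Let $P\subset\R^3$ be a set of $n\geq3$ points, not all on a line. Then there are $a,b\in P$ such that the triangles $abp$, with $p\in P$, have $\gg n/\Phi(n)$ distinct areas.
\end{theorem}

\subsection{Further results}

Theorem \ref{areas} is the first case of a statement about simplices of codimension one.

\begin{theorem}\label{volumes}
Let $d\geq3$, and let $P\subset\R^d$ be a set of $n$ points which is not contained in a $(d-2)$-flat. Then $P$ spans at least $c(d)\,n/\Phi(n)$ simplices of dimension $d-1$ which have distinct volumes and share $d-1$ vertices, where $c(d)>0$.
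\end{theorem}

The exponent is again optimal. Equally spaced points on $d-1$ parallel lines spanning a hyperplane give at most $n$ distinct non-zero volumes.

\section{Proofs of Preliminary Results}

We begin with some identities. For distinct forms $a,p$ in a system, put $\lambda_v(a,p):=\sum_i\lambda_v(\zeta_{a,i},p)\geq0$. By \eqref{PF},
\begin{equation}\label{total}
\sum_v\lambda_v(a,p)=s(a)+s(p),\qquad s(p):=m\sum_jh(\zeta_{p,j})+\frac{m^2c_0}{2}.
\end{equation}
With $\Omega_v(p):=m\sum_j\log\|\zeta_{p,j}\|_v+m^2c_0\iota_v/2$, we also have
\begin{equation}\label{local}
\lambda_v(a,p)=-\log|\Res(a,p)|_v+\Omega_v(a)+\Omega_v(p).
\end{equation}
Define a pseudometric on the system by $\rho(p,q):=\sum_v|\Omega_v(p)-\Omega_v(q)|$. If $q\in[p]_a$, then \eqref{total} and \eqref{local} give
\begin{equation}\label{mates}
\rho(p,q)=\sum_v|\lambda_v(a,p)-\lambda_v(a,q)|\leq 2s(a)+s(p)+s(q).
\end{equation}

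\subsection*{Proof of Lemma \ref{balls}}

If $v$ is finite, take the counting measure on the sets $\{y:\delta_v(x,y)\leq e^{-\tau}\}$. These sets partition $\PP^1(K)$, and all three properties are immediate.

If $v$ is archimedean, regard $\PP^1(K)$ as a subset of a sphere $S\subset\R^3$ of diameter $1$. Give the Euclidean balls of radius $r$ the measure $du/\vol(B_r)$, where $u$ is the centre, and discard those which contain all of $S$. The remaining balls through a given point of $S$ have measure
$$w(r)=1-\max\{0,1-1/(2r)\}^3.$$
Those through two points at distance $\delta$ have measure $\kappa(\delta/r)-1+w(r)$, where $\kappa(t)$ is the proportion of a unit ball covered by its translate through distance $t$. The function $\kappa$ is Lipschitz and compactly supported, and $\kappa(0)=1$. Hence
$$\int_0^\infty\big(\kappa(\delta/r)-1+w(r)\big)\frac{dr}{r}$$
converges. By Frullani's integral it equals $-\log\delta+c_0$, where $c_0\geq0$ is its value at $\delta=1$.

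Now assign to the radius $r$ the depth $\tau=\int_r^\infty w(t)\,dt/t$, and divide the measure on balls of radius $r$ by $w(r)$. This gives (i) and (ii). For (iii), note that $\tau\leq\max\{0,-\log r\}+O(1)$, and that two points in a ball of radius $r$ have $\delta\leq\min\{1,2r\}$. \qed

\subsection*{Proof of Lemma \ref{subsets}}

Fix $a$. The classes which have less than a proportion $\gamma$ of their elements in $Q'$ together contain at most $\gamma|Q|$ elements of $Q'$. Sum over $a$, and add the $\gamma|Q|^2$ pairs which were already exceptional. \qed

\subsection*{Proof of Lemma \ref{balanced}}

For $Q_1\subset Q$, choose four distinct elements of $Q_1$ at random, and a random root of each. Let $\Theta(Q_1)$ be $1$ plus the expected height of the cross-ratio of these roots. The order of the roots changes this height by only $O(1)$. Since $N$ is large, the lemma follows from two claims.

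\begin{claim}\label{scale}
After a change of variables, there are $T\geq1$ and $Q_1\subset Q$ with $|Q_1|\geq|Q|/4$, such that all roots in $Q_1$ have height at most $T$, and $\Theta(Q_1)\gg T/L$.
\end{claim}

\begin{proof}
Put $n=|Q|$ and $H(p)=1+\max_jh(\zeta_{p,j})$. Choose coordinates and $T_0\geq1$ so that
$$Q_0:=\{p\in Q:H(p)\leq T_0\}$$
has at least $n/4$ elements, with $T_0$ at most twice the infimum of its possible values. Then in every coordinate system, fewer than $n/4$ elements have $H(p)<T_0/2$. Let $C_1$ be a large absolute constant, and call $a$ \emph{high} if $H(a)>C_1T_0$.

Suppose first that at most $n/2$ elements are high. Let $Q_1$ consist of the others, and put $T=C_1T_0$. Given three distinct roots, move them to $0,1,\infty$. At least half of $Q_1$ then has a root of height at least $T_0/2-1$. Hence $\Theta(Q_1)\gg T_0$, as required.

Now suppose that more than $n/2$ elements are high. By Lemma \ref{subsets}, at least $n/4$ high elements $a$ have the following property: at least half of $Q_0$ is covered by sets $D=[p]_a\cap Q_0$ with $|D|\geq4$. We will show that, for these $a$, the numbers $H(a)$ lie in only $O(L)$ dyadic intervals.

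Fix such $a$ and $D$. By \eqref{mates}, the $\rho$-diameter of $D$ is $O(H(a))$. Let $p_1,p_2,p_3\in D$ be distinct, and put $\mu_v=\min_i\lambda_v(a,p_i)$. Each $p_i$ has a root $\zeta$ with $\lambda_v(\xi,\zeta)\geq\mu_v/4$ for some root $\xi$ of $a$. The same $\xi$ must occur twice, so the triangle inequality for $\delta_v$ gives
$$\mu_v\ll\iota_v+\sum_{i<j}\lambda_v(p_i,p_j).$$
Thus $\sum_v\mu_v\ll T_0$. For large $C_1$, it follows from \eqref{total} and \eqref{mates} that
$$\rho(p_1,p_2)+\rho(p_1,p_3)\geq\sum_v(\lambda_v(a,p_1)-\mu_v)\geq H(a)/2.$$
In particular, no point is within distance $H(a)/16$ of three elements of $D$.

Let $n(p,r)=|\{q\in Q_0:\rho(p,q)\leq r\}|$. We have shown that, for an absolute constant $C_2$ and every $p\in D$,
$$\sum_{q\in D}n(q,H(a)/16)\leq2\,n(p,C_2H(a)).$$
Let $\varphi(r)$ be the mean of $\log n(p,r)$ over $p\in Q_0$. This function is non-decreasing, with values in $[0,L]$. Applying the arithmetic-geometric mean inequality on each $D$, we obtain
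$$\varphi(C_2H(a))-\varphi(H(a)/16)\geq\tfrac12\log2.$$
This can happen for $H(a)$ in only $O(L)$ dyadic intervals.

Consequently there is $T>C_1T_0$ such that $T/2<H(a)\leq T$ for $\gg n/L$ elements $a$. Take $Q_1=\{p:H(p)\leq T\}\supset Q_0$. With probability $\gg1/L$, the first three random roots have height at most $T_0$ and the fourth has height at least $T/2-1$. The fourth root is a fixed rational function of the other three and of the cross-ratio. So, by \eqref{heights}, the cross-ratio then has height $\gg T$, provided that $C_1$ is large.
\end{proof}

\begin{claim}\label{signal}
If $Q_1\subset Q$ and $|Q_1|\geq|Q|/4$, then $\Sigma(Q_1)\gg\Theta(Q_1)$.
\end{claim}

\begin{proof}
We first show that $\Sigma(Q_1)\gg1$. Let $v$ be archimedean, let $p_1,\dots,p_{10}\in Q_1$ be distinct, and let $\xi_i$ be a root of $p_i$. Consider the matrix with zero diagonal and off-diagonal entries $\exp(-2\lambda_v(\xi_i,p_j))$. Up to a scaling of rows and columns it is $(|p_j(\xi_i)|_v^2)$, so its rank is at most $(m+1)^2\leq9$.

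Suppose that in each row the off-diagonal entries are within a factor $1.1$ of each other. After scaling the rows, the matrix differs by at most $0.9$ in operator norm from the matrix with zero diagonal and all other entries $1$. The latter has least singular value $1$, so our matrix is invertible, which is impossible. Hence $|\lambda_v(\xi_i,p_j)-\lambda_v(\xi_i,p_l)|\gg1$ for some distinct $i,j,l$. Averaging over the ten forms, their roots and the archimedean places gives $\Sigma(Q_1)\gg1$.

It remains to show that $\Theta(Q_1)\ll1+\Sigma(Q_1)$. Choose four distinct random elements of $Q_1$. Let $p,q$ be two of them, and let $\xi,\xi'$ be random roots of the other two. The number
$$\alpha=\frac{p(\xi)q(\xi')}{q(\xi)p(\xi')}$$
satisfies
$$-\log|\alpha|_v=\big(\lambda_v(\xi,p)-\lambda_v(\xi,q)\big)-\big(\lambda_v(\xi',p)-\lambda_v(\xi',q)\big).$$
Therefore $\E\,h(\alpha)\leq\Sigma(Q_1)$. If $m=1$, then $\alpha$ is a cross-ratio of four random roots, and we are done.

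If $m=2$, choose eight distinct random elements. Let $p_1,p_2,p_3$ be three of them, and let $\xi_1,\dots,\xi_5$ be random roots of the other five. Form the $3\times5$ matrix with entries
$$\alpha_{ir}=\frac{p_i(\xi_r)p_1(\xi_5)}{p_1(\xi_r)p_i(\xi_5)},$$
and let $[rst]$ denote its minor on the columns $r,s,t$. Each entry has expected height at most $\Sigma(Q_1)$. Suppose that $p_1,p_2,p_3$ are linearly independent. By Vandermonde's formula, $[rst]$ equals $\det(\xi_r,\xi_s)\det(\xi_r,\xi_t)\det(\xi_s,\xi_t)$ multiplied by a non-zero constant and by a non-zero factor for each of the three columns. Hence
$$\frac{[125][345]}{[135][245]}=\frac{\det(\xi_1,\xi_2)\det(\xi_3,\xi_4)}{\det(\xi_1,\xi_3)\det(\xi_2,\xi_4)}.$$
By \eqref{heights}, this cross-ratio has height $\ll1+\sum_{i,r}h(\alpha_{ir})$. No two-dimensional space contains more than half of $Q_1$. So, whatever the other five elements are, $p_1,p_2,p_3$ are linearly independent with probability at least $1/4$. Taking expectations finishes the proof of the claim, and with it the lemma.
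\end{proof}

\subsection*{Proof of Lemma \ref{mainlemma}}

The required subset will consist of the forms having a root in one deep ball. We show that deep balls are small and retain a share of most classes, and then that they carry a substantial part of the total overlap.

Put $n=|Q|\geq k$, $W=TL$ and $M=k^{1/2}$. Thus
\begin{equation}\label{lower}
\Sigma(Q)\geq L^{-3}W.
\end{equation}
By \eqref{mates}, there is a constant multiple $\sigma$ of $T$ such that every class has $\rho$-diameter at most $\sigma$.

\medskip\noindent\emph{Normalising the weights.}
Choose $a,p\in Q$ uniformly and independently. The weight $\Omega_v(p)$ may be very large, so we compare it with that of a nearby form, chosen by the standard device of exponential weighting (see, for example, \cite{MT}). Given $p$, and independently of $a$, choose $o\in Q$ with probability
$$e^{-\rho(p,o)/\sigma}/Z(p),\qquad Z(p):=\sum_{q\in Q}e^{-\rho(p,q)/\sigma}\geq1.$$
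Given $p$, the entropy of $o$ equals $\E[\rho(p,o)\mid p]/\sigma+\log Z(p)$, and it is at most $L$. Hence $U_v:=\Omega_v(p)-\Omega_v(o)$ satisfies $\sum_v\E|U_v|\leq\sigma L\ll W$.

Let $\G$ be the event that $a\neq p$ and $|[p]_a|\geq k$. It has probability at least $1-\gamma$. Define
$$Y:=(a,[p]_a,o),\quad G_v:=\lambda_v(a,p)-U_v\qquad\text{on }\G,$$
and $Y:=a$, $G_v:=0$ off $\G$. Then $Y$ determines $a$ and whether $\G$ holds. By \eqref{local}, it also determines $G_v$.

As $p$ varies in a class, each of $e^{-\rho(p,o)/\sigma}$ and $Z(p)$ changes by a factor of at most $e$. Since $e^2<8$, it follows that on $\G$,
\begin{equation}\label{diffuse}
\Pr[p=q\mid Y]\leq8/|[p]_a|\qquad\text{for every }q\in Q.
\end{equation}
Let $p'$ be a conditionally independent copy of $p$ given $Y$. The event $p=p'$ has probability at most $8/k$ on $\G$, and exactly $1/n$ off $\G$. So
\begin{equation}\label{diagonal}
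\Pr[p=p']\leq9/k.
\end{equation}

\medskip\noindent\emph{Deep and shallow balls.}
We write $\E[X;A]$ for the expectation of $X$ restricted to an event $A$. Put
$$T_v:=\E[\lambda_v(a,p);a\neq p]+\E|U_v|+\iota_v.$$
Then $\E|G_v|\leq T_v$ and $\sum_vT_v\ll W$. Places with $T_v=0$ contribute nothing below and are ignored.

For a ball $B$, let $B(q)\in\{0,1,2\}$ be the number of roots of $q$ in $B$, counted with multiplicity. Integrals are taken over the balls at $v$, with respect to $d\nu_{v,\tau}\,d\tau$. By Lemma \ref{balls}, the integral of $B(q)$ over the balls of any one depth is $m\leq2$, and $\lambda_v(a,p)=\int B(a)B(p)$ when $a\neq p$. For $R\geq L$ define
\begin{align*}
\lambda_v^R(a,p)&:=\int_{\tau\leq RT_v}B(a)B(p)\leq4RT_v,\\
\Lambda_v(R)&:=\E[\lambda_v(a,p)-\lambda_v^R(a,p);a\neq p],\\
V_v&:=\int_{\tau\leq MT_v}\Var\big(\E[B(p)\mid Y]\big).
\end{align*}
The first of these makes sense also when $a=p$. Put $\Lambda(R)=\sum_v\Lambda_v(R)$ and $V=\sum_vV_v$.

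Let $L\leq R\leq M$, and let $B$ have depth $\tau>RT_v$. By Lemma \ref{balls}(iii), any two distinct elements $q,q'$ of $Q_B:=\{q\in Q:B(q)>0\}$ satisfy $\lambda_v(q,q')\geq2\tau/3$. The definition of $T_v$ then gives $|Q_B|(|Q_B|-1)\leq2n^2/R$. Therefore
\begin{equation}\label{small}
|Q_B|\leq3R^{-1/2}n,\qquad\E B(p)\leq6R^{-1/2}.
\end{equation}
Finally, put $f_B:=\Pr[p\in Q_B\mid Y]$.

\begin{claim}\label{retain}
Let $L\leq R\leq M$ and $\eta>0$. Let $\mathcal F_B$ be the event that $a\neq p$, and that either $\G$ fails or $f_B<\eta$. Then
$$\sum_v\int_{\tau>RT_v}\E[B(a)B(p);\mathcal F_B]\ll(\gamma+\eta+R^{-1/2})W.$$
\end{claim}

\begin{proof}
By \eqref{total}, the pairs for which $\G$ fails contribute $O(\gamma T)$. On $\G$, if $B(a)B(p)>0$ then $G_v+U_v\geq2\tau/3$. So $U_v\geq\tau/3$ or $G_v\geq\tau/3$.

In the first case we use the independence of $a$ from $(p,o)$. By \eqref{small}, the contribution at $v$ is at most
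$$6R^{-1/2}\int\E[B(p);U_v\geq\tau/3]\leq36R^{-1/2}\,\E|U_v|.$$
In the second case we condition on $Y$, which determines $a$, $G_v$ and $f_B$. Since $\E[B(p)\mid Y]\leq2f_B<2\eta$, the contribution at $v$ is at most
$$2\eta\int\E[B(a);G_v\geq\tau/3]\leq12\eta\,\E|G_v|.$$
Now sum over $v$.
\end{proof}

\begin{claim}\label{variance}
We have $V\leq\Lambda(M)+O(MW/k)$.
\end{claim}

\begin{proof}
Expanding the variance gives $V_v=\E\lambda_v^M(p,p')-\E\lambda_v^M(a,p)$. All of $a,p,p'$ are uniformly distributed. By \eqref{total} and \eqref{diagonal},
$$\sum_v\E\lambda_v^M(p,p')\leq2\E s(p)+O(MW/k).$$
By \eqref{total} again,
$$\sum_v\E\lambda_v^M(a,p)\geq2(1-1/n)\E s(p)-\Lambda(M).$$
Subtract, and use $s(p)\ll T$ and $n\geq k$.
\end{proof}

\begin{claim}\label{deep}
We have $\Lambda(M)>L^{-280}W$.
\end{claim}

\begin{proof}
Put $\eps=L^{-280}$ and suppose that $\Lambda(M)\leq\eps W$. The hypotheses give $\gamma\leq\eps$ and $M/k\leq\eps$, so $V\ll\eps W$ by Claim \ref{variance}. We will contradict \eqref{lower}.

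The first step is to show that
\begin{equation}\label{tails}
\Lambda(R)\ll R^{-1/2}W\qquad\text{for }L\leq R\leq L^{70}.
\end{equation}
Take $\eta=12R^{-1/2}$, and let $B$ have depth greater than $RT_v$. If $f_B\geq\eta$, then \eqref{small} gives $\E[B(p)\mid Y]-\E B(p)\geq f_B/2$. Hence
$$\E[B(a)B(p);f_B\geq\eta]\leq4\E[f_B;f_B\geq\eta]\leq\frac{16}{\eta}\Var\big(\E[B(p)\mid Y]\big).$$
Use this for depths up to $MT_v$, and note that greater depths contribute at most $\Lambda(M)$. Together with Claim \ref{retain}, this yields
$$\Lambda(R)\ll(\gamma+R^{-1/2})W+R^{1/2}V+\Lambda(M),$$
and \eqref{tails} follows.

Now put $R_1=L^7$, $R_2=L^{70}$ and $R_3=L^{105}$. Fix $v$ and a point $\xi\in\PP^1(K)$, write $D=R_1T_v$, and define a function on $Q$ by
$$g(q)=g_{v,\xi}(q):=\int_{\tau\leq D}1_B(\xi)\big(B(q)-\E B(p)\big).$$
It has mean zero, and $|g|\leq2D$. Since $\int_{\tau\leq D}1_B(\xi)=D$, the Cauchy--Schwarz inequality gives
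\begin{equation}\label{CS1}
\E\big(\E[g(p)\mid Y]^2\big)\leq DV_v
\end{equation}
and
\begin{equation}\label{CS2}
\E g(p)^2=\int_{\tau\leq D}1_B(\xi)\,\E[B(p)g(p)]\leq(DI)^{1/2},
\end{equation}
where
$$I:=\int_{\tau\leq R_2T_v}\big(\E[B(p)g(p)]\big)^2=\E\big[g(a)g(p)\lambda_v^{R_2}(a,p)\big].$$

To bound $I$, we approximate $\lambda_v^{R_2}$ by a function of $Y$ plus a function of $(p,o)$. Let $\psi(t)$ be the point of $[-R_3T_v,R_3T_v]$ nearest to $t$, and put $X=\psi(G_v)+\psi(U_v)$. The function $\psi$ is odd, non-decreasing and $1$-Lipschitz. On $\G$, the number $X$ therefore differs by at most $\lambda_v-\lambda_v^{R_2}$ from
$$\psi(\lambda_v^{R_2}-U_v)+\psi(U_v).$$
This expression lies in $[0,\lambda_v^{R_2}]$. It equals $\lambda_v^{R_2}$ unless $|U_v|>R_3T_v/2$, and that event has probability at most $2/R_3$. Off $\G$, we have $|X-\lambda_v^{R_2}|\ll R_3T_v$. Altogether,
$$\E|X-\lambda_v^{R_2}|\ll\Lambda_v(R_2)+(R_2/R_3+\gamma R_3)T_v.$$

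We have $\E[g(a)g(p)\psi(U_v)]=0$, because $g(a)$ has mean zero and is independent of $(p,o)$. Also, conditioning on $Y$ and applying \eqref{CS1},
$$\big|\E[g(a)g(p)\psi(G_v)]\big|\leq2DR_3T_v(DV_v)^{1/2}\leq2D^2R_3(T_vV_v)^{1/2}.$$
It follows that $I\ll D^2e_v$, where
$$e_v:=\Lambda_v(R_2)+(R_2/R_3+\gamma R_3)T_v+R_3(T_vV_v)^{1/2}.$$
By \eqref{CS2}, we obtain $\E|g_{v,\xi}(p)|\ll(R_1T_v)^{3/4}e_v^{1/4}$, uniformly in $\xi$. Moreover $\sum_ve_v\ll L^{-35}W$, by \eqref{tails}, the bound $V\ll\eps W$ and the Cauchy--Schwarz inequality.

In the definition of $\Sigma(Q)$, the balls of depth at most $R_1T_v$ contribute $g_{v,\xi}(p)-g_{v,\xi}(q)$ to the difference $\lambda_v(\xi,p)-\lambda_v(\xi,q)$. The deeper balls contribute $O(\Lambda(R_1))$ in total. So H\"older's inequality and \eqref{tails} give
$$\Sigma(Q)\ll(L^7W)^{3/4}(L^{-35}W)^{1/4}+\Lambda(R_1)\ll L^{-7/2}W.$$
This contradicts \eqref{lower}.
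\end{proof}

We can now choose the ball. By Claim \ref{deep},
$$\sum_v\int_{\tau>MT_v}\Pr[a,p\in Q_B,\ a\neq p]\geq\tfrac14L^{-280}W,$$
and the left side is finite. Apply Claim \ref{retain} with $R=M$ and $\eta=\gamma$. Since $M^{-1/2}\leq\gamma$,
$$\sum_v\int_{\tau>MT_v}\Pr[a,p\in Q_B,\ \mathcal F_B]\ll\gamma W.$$
Hence there is a ball $B$ of depth greater than $MT_v$ with $|Q_B|\geq2$ and
$$\Pr[\mathcal F_B\mid a,p\in Q_B,\ a\neq p]\ll L^{280}\gamma.$$

If $\G$ holds and $|[p]_a\cap Q_B|<\gamma k/8$, then $f_B<\gamma$ for every choice of $o$, by \eqref{diffuse}. Thus all but a proportion $O(L^{280}\gamma)$ of the pairs of distinct elements of $Q_B$ satisfy $|[p]_a\cap Q_B|\geq\gamma k/8$. In particular $|Q_B|\geq\gamma k/8\geq1/\gamma$, so the diagonal pairs form a proportion at most $\gamma$ of $Q_B^2$. Therefore $Q_B$ is $(\gamma k/8,L^{281}\gamma)$-degenerate. By \eqref{small}, $|Q_B|\leq3k^{-1/4}n$. \qed

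\section{Proofs of Main Results}

\subsection*{Proof of Theorem \ref{resultants}}

We may assume that $N$ is large. It is enough to find one good element $a$. Indeed, if more than half of the elements failed the bound, with a suitably smaller constant, then we could apply the result to the set of those elements.

The preliminary lemmas combine as follows.

\begin{claim}\label{step}
Let $Q$ be a non-empty $(k,\gamma)$-degenerate system, with $\gamma\leq L^{-300}$ and $k\geq\gamma^{-5}$. Then there is a non-empty $(\gamma^2k,L^{300}\gamma)$-degenerate system $Q'$ such that either $Q'$ has smaller degree and $|Q'|\leq|Q|$, or $Q'$ has the same degree and $|Q'|\leq k^{-1/6}|Q|$.
\end{claim}

\begin{proof}
Suppose that $m=2$ and that more than $|Q|/8$ elements lie in a two-dimensional space. By Lemma \ref{subsets}, these elements form a $(\gamma k,128\gamma)$-degenerate system. Let $F_1,F_2$ be two of them, and write each of them as $p=\alpha_pF_1+\beta_pF_2$. Then
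$$\Res(a,p)=(\alpha_a\beta_p-\alpha_p\beta_a)^2\Res(F_1,F_2).$$
So the linear forms with coefficients $(\alpha_p,\beta_p)$ make up a system of degree $1$ with the same classes.

Otherwise Lemma \ref{balanced} provides a balanced subset of size at least $|Q|/4$. It is $(\gamma k,32\gamma)$-degenerate by Lemma \ref{subsets}, so Lemma \ref{mainlemma} applies to it. The resulting system is $(4\gamma^2k,32L^{281}\gamma)$-degenerate, and its size is at most
$$3(\gamma k)^{-1/4}|Q|\leq3k^{-1/5}|Q|\leq k^{-1/6}|Q|.\qedhere$$
\end{proof}

Put
$$J=\left\lceil(L/\log L)^{1/3}\right\rceil,\qquad\gamma_0=L^{-300(J+1)},\qquad k_0=\gamma_0^{-4J}.$$
Then $k_0^2=L^{O(J^2)}\leq\Phi(N)$, if $C_0$ is large enough. Suppose, for a contradiction, that for every $a\in Q$ the resultant $\Res(a,p)$ takes at most $N/k_0^2$ values.

Factorise each form over $\C$. Consider the $\Q$-algebra generated by the coordinates of the vectors $\zeta_{p,j}$ and by the inverses of the resultants of distinct forms. It is finitely generated, so its quotient by a maximal ideal is a number field $K$. In this quotient the resultants remain non-zero, and equal resultants remain equal. We thus obtain a system of $N$ forms over $K$ in which each $a$ has at most $N/k_0^2$ classes.

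At most $N^2/k_0$ pairs have a class of size less than $k_0$, and there are $N\leq N^2/k_0$ diagonal pairs. Since $2/k_0\leq\gamma_0$, the system is $(k_0,\gamma_0)$-degenerate.

For $0\leq j\leq J$, put $\gamma_j=L^{300j}\gamma_0$ and $k_j=\gamma_0^{2j}k_0$. Then $\gamma_j\leq L^{-300}$ and $k_j\geq\gamma_0^{-2J}\geq\gamma_j^{-5}$. For $j<J$ we also have $\gamma_j^2k_j\geq k_{j+1}$. So Claim \ref{step} can be applied $J$ times in succession, and the system obtained after $j$ steps is $(k_j,\gamma_j)$-degenerate.

The degree drops at most once. Each of the other steps multiplies the size by at most $\gamma_0^{J/3}\leq L^{-100J^2}$. Since $J^3\log L\geq L$, the last system has size at most
$$NL^{-100J^2(J-1)}<1.$$
But it is non-empty, which is the desired contradiction. \qed

\subsection*{Proof of Theorem \ref{areas}}

To choose the common vertex we use Beck's Theorem \cite{Beck}. The statement below follows from his result for hyperplanes in $\R^{j+1}$ by a generic projection.

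\begin{theorem}\label{beck}
For every $j\geq1$ there is $b_j>0$ such that any $n$ points in a Euclidean space either include $b_jn$ points of one $j$-flat, or span at least $b_jn^{j+1}$ distinct $j$-flats.
\end{theorem}

To a vector $u=(u_1,u_2,u_3)\in\R^3$, attach the form
$$f_u:=(u_1+iu_2)X_1^2+2u_3X_1X_2-(u_1-iu_2)X_2^2.$$
For two quadratic forms with coefficients $(A,B,C)$ and $(A',B',C')$, we have the classical identity
$$4\Res=(BB'-2AC'-2A'C)^2-(B^2-4AC)(B'^2-4A'C').$$
For $f_u$ and $f_w$, the three brackets are $4u\cdot w$, $4|u|^2$ and $4|w|^2$. Therefore
\begin{equation}\label{cross}
\Res(f_u,f_w)=4\big((u\cdot w)^2-|u|^2|w|^2\big)=-4|u\times w|^2.
\end{equation}
In particular, pairwise non-parallel vectors give pairwise coprime forms.

We may assume that $n$ is large. Apply Theorem \ref{beck} with $j=1$. Suppose that a line contains $\gg n$ points of $P$. Let $a$ be the first point of $P$ on this line, and let $b\in P$ be off the line. As $p$ runs along the line, the triangles $abp$ have distinct areas, and we are done.

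Otherwise $P$ spans $\gg n^2$ lines, and so some $b\in P$ lies on $\gg n$ of them. Choose a point $p\in P\setminus\{b\}$ on each of these lines, and apply Theorem \ref{resultants} to the forms $f_{p-b}$. It gives a point $a$ for which $\Res(f_{a-b},f_{p-b})$ takes $\gg n/\Phi(n)$ values. By \eqref{cross}, this resultant is $-16$ times the squared area of the triangle $abp$. \qed

\section{Proofs of Results in Higher Dimensions}

\subsection*{Proof of Theorem \ref{volumes}}

We use induction on $d$, starting from Theorem \ref{areas}. In this proof the implied constants may depend on $d$, and we may assume that $n$ is large. Apply Theorem \ref{beck} with $j=d-2$.

Suppose first that $P$ spans $\gg n^{d-1}$ flats of dimension $d-2$. By the pigeonhole principle, there are $d-2$ points of $P$ spanning a $(d-3)$-flat $F$, such that $\gg n$ distinct flats are obtained by joining $F$ to a further point of $P$. Choose one such point $p$ for each flat, and project orthogonally along $F$ onto $\R^3$, sending $F$ to the origin. The images $u_p$ are pairwise non-parallel. The simplex formed by the $d-2$ fixed points together with $a$ and $p$ has volume equal to a fixed positive multiple of $|u_a\times u_p|$. The result now follows from Theorem \ref{resultants} and \eqref{cross}.

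Otherwise, a subset $P'\subset P$ of size $\gg n$ has affine span $H$ of dimension $j$, where $1\leq j\leq d-2$. Then $P'$ spans $\gg n/\Phi(n)$ simplices of dimension $j$ which have distinct volumes and share $j$ vertices. For $j=1$ this is clear. For $j\geq2$ it is the induction hypothesis, applied with $H$ regarded as a hyperplane in $\R^{j+1}$.

Since $P$ spans a flat of dimension at least $d-1$, we can choose $d-1-j$ points of $P$ which, together with $H$, span a $(d-1)$-flat. Adding these points as vertices multiplies the volume of every $j$-simplex in $H$ by the same positive number. This completes the induction. \qed

\section*{Concluding remarks - the remaining gap}

The factor $\Phi(n)$ arises because each application of Lemma \ref{mainlemma} loses a power of $\log n$ in the proportion of exceptional pairs, and the size of the classes must be large enough to absorb these losses. The argument therefore does not decide whether $|\Delta(P)|\gg n$ for all non-collinear $P\subset\R^3$. It is also specific to codimension one, since it depends on the factorisation \eqref{shape}. For triangles in $\R^4$, the squared distance to a line is an irreducible quadratic form, and no such factorisation is available.

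\end{document}
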